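\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\eu}{\mathsf{eu}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Koszulity for symplectic reflection algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

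\begin{abstract}
We prove that category $\cO$ of a rational Cherednik algebra is standard Koszul, for every complex reflection group and every parameter. We also prove that a symplectic reflection algebra at $t=0$, completed at any point of its Calogero--Moser space, is Morita equivalent to the completion of a Koszul algebra. Neither result requires the underlying singularity to have a symplectic resolution. Both come from a version of nonabelian Hodge theory for these algebras, in which harmonic metrics on simple modules are constructed by linear algebra.
\end{abstract}

\subjclass[2020]{16S37; 16G99, 20C08, 14B05}
\keywords{symplectic reflection algebra, category $\cO$, Koszul algebra, formality}

\maketitle

\section{Introduction}

Few symplectic singularities have symplectic resolutions. For character varieties of type $A$, Bellamy and Schedler \cite{BS} show that resolutions occur only in genus one and two, and then only for a short list of groups. For the quotients $(\h\oplus\h^*)/W$, which include the local models of character varieties in genus one, the only irreducible complex reflection groups that give a resolution are $S_n$, $G(\ell,1,n)$ and $G_4$ \cite{Bel}. Much of the representation theory of quantized symplectic singularities has been developed by means of a resolution. In particular, Braden, Licata, Proudfoot and Webster \cite{BLPW} conjecture that category $\cO$ of a symplectic resolution is Koszul. One would like to know what remains true when there is no resolution.

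Character varieties suggest where to look. Their local structure, as used in \cite{BS}, is governed by quadratic algebras whether or not a resolution exists. One explanation is that semi-simple local systems carry harmonic metrics, which makes their derived endomorphism algebras formal \cite{GM,Sim}. In this article we show that the same mechanism operates for symplectic reflection algebras, including for the infinite-dimensional modules of category $\cO$.

We first fix notation. Let $(V,\omega)$ be a complex symplectic vector space of dimension $2n$ and let $G<Sp(V)$ be finite. For a symplectic reflection $s\in G$, let $\omega_s$ be the $2$-form that equals $\omega$ on the plane $\im(1-s)$ and has radical $V^s$. Given $t\in\C$ and a class function $\gamma$ on the symplectic reflections, the symplectic reflection algebra of \cite{EG} is
\begin{equation}\label{e:H}
H=H_\kappa=(TV\rtimes G)/\big([u,v]-\kappa(u,v)\big),\qquad \kappa=t\,\omega+\sum_s\gamma_s\,\omega_s\,s .
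\end{equation}
If $G=W$ is a complex reflection group, $V=\h\oplus\h^*$ and $t=1$, this is a rational Cherednik algebra. Its category $\cO$ consists of the finitely generated modules on which $\h$ acts locally nilpotently. By \cite{GGOR} it is a highest weight category. Its standard, costandard and simple objects $\Delta(\tau)$, $\nabla(\tau)$, $L(\tau)$ are indexed by the irreducible representations $\tau$ of $W$. Our main result is:

\begin{thm}\label{t:O}
For every complex reflection group $W$ and every parameter, category $\cO$ is standard Koszul. That is, $\cO$ is equivalent to the category of finite-dimensional modules over a finite-dimensional Koszul algebra, over which the standard modules have linear projective resolutions and the costandard modules have linear injective resolutions.
\end{thm}

For $S_n$ and $G(\ell,1,n)$, Koszulity was conjectured by Chuang and Miyachi and proved in \cite{RSVV,Los,Web}, building on \cite{SVV}. Those proofs compare $\cO$ with categories attached to affine Lie algebras or to quivers, and rest on the decomposition theorem. To our knowledge, for a general group $W$ it was not known that $\cO$ has a positive grading at all. The proof given here is uniform in $W$ and uses no sheaf theory.

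Theorem~\ref{t:O} gives the usual numerical statements of Kazhdan--Lusztig theory. Set
\[
p_{\sigma\tau}(v)=\sum_i\dim\Ext^i_\cO(\Delta(\sigma),L(\tau))\,v^i,\qquad
q_{\sigma\tau}(v)=\sum_i[\rad^i\Delta(\sigma)/\rad^{i+1}\Delta(\sigma):L(\tau)]\,v^i .
\]

\begin{cor}\label{c:KL}
We have $\dim\Ext^i_\cO(L(\tau),\nabla(\sigma))=\dim\Ext^i_\cO(\Delta(\sigma),L(\tau))$ for all $i$, and
\[
\sum_i\dim\Ext^i_\cO(L(\tau),L(\tau'))\,v^i=\sum_\sigma p_{\sigma\tau}(v)\,p_{\sigma\tau'}(v),\qquad
\sum_\sigma p_{\sigma\tau}(-v)\,q_{\sigma\tau'}(v)=\delta_{\tau\tau'} .
\]
\end{cor}

It also shows that Hecke algebras are graded in all types. For $G(\ell,1,n)$, gradings were constructed in \cite{BrKl}.

\begin{cor}\label{c:Hecke}
The Hecke algebra of a complex reflection group, at any nonzero complex values of its parameters, has a non-negative grading whose degree zero part is semi-simple.
\end{cor}

\begin{remark}
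We do not obtain a combinatorial formula for the polynomials $p_{\sigma\tau}$, nor a description of the Koszul dual category.
\end{remark}

\subsection{Local structure}

For an arbitrary finite group $G<Sp(V)$ there is no category $\cO$. For finite-dimensional modules we have the following analogue of the theorems of Goldman--Millson and Simpson.

\begin{thm}\label{t:fd}
Let $\kappa$ be arbitrary and let $M$ be a finite-dimensional semi-simple $H_\kappa$-module. Then the dg algebra $R\Hom_H(M,M)$ is formal, and multiplication by $\omega^k$ is an isomorphism $\Ext^{n-k}_H(M,M)\to\Ext^{n+k}_H(M,M)$ for $0\le k\le n$.
\end{thm}

When $t=0$, the algebra $H$ is a finite module over its centre $Z$, which is finitely generated \cite{EG}. The Calogero--Moser space $\Spec Z$ is a Poisson deformation of $V/G$.

\begin{cor}\label{c:CM}
Let $t=0$ and let $\m$ be a maximal ideal of $Z$. The $\m$-adic completion of $H$ is Morita equivalent to the completion of a Koszul algebra.
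\end{cor}

For $n=1$ the algebra $H$ is $2$-Calabi--Yau, and its local structure is described in \cite{BGV}, which is the result applied to surface groups in \cite{BS}. Kaledin's conjecture that symplectic singularities are formally conical, verified for character varieties of type $A$ in \cite{BS}, has now been proved in general \cite{XZ}. Corollary~\ref{c:CM} is a noncommutative refinement of it for Calogero--Moser spaces.

\subsection{Harmonic forms}

Fix a $W$-invariant Hermitian inner product on $\h$. Let $y_1,\dots,y_n$ be an orthonormal basis and $x_1,\dots,x_n\in\h^*$ the dual basis. The modules in $\cO$ are graded by the generalized eigenspaces of the Euler element. The key to Theorem~\ref{t:O} is:

\begin{thm}\label{t:harm}
Every simple module in $\cO$ has a $W$-invariant positive definite Hermitian form, for which the graded pieces are orthogonal, such that for all $i,l$,
\begin{equation}\label{e:harm}
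[x_i,y_l^*]=[x_l,y_i^*],\qquad [x_l^*,x_i]=[y_l,y_i^*],\qquad \sum_i x_ix_i^*=\sum_i y_i^*y_i .
\end{equation}
\end{thm}

A unitary module is one with $x_i^*=y_i$, and then \eqref{e:harm} is automatic. In that case the Hodge theory of the Koszul complex was studied in \cite{Ciu,HW}. Theorem~\ref{t:harm} provides a substitute for unitarity that is always available. It is similar in spirit to the proposal of Schmid and Vilonen \cite{SV} for real groups.

The equations \eqref{e:harm} place the module in a twistor family, and so give a second differential on the complex that computes $\Ext$. Formality is then deduced by the argument of \cite{DGMS}. For finite-dimensional modules, treated in Section~\ref{s:fd}, we follow Verbitsky's treatment of hyperholomorphic bundles \cite{Ver} (see also \cite{KL}). The Kempf--Ness theorem takes the place of the Hermite--Einstein equation, as in \cite{Kr,King}.

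For category $\cO$, treated in Section~\ref{s:O}, the Kempf--Ness theorem does not apply and the complex is not a Hilbert space. We construct the form one degree at a time, by a step that resembles Nakajima's hyperk\"ahler reflection functors \cite{Nak}. We then replace the Laplacian by a triangular operator. Appendix~\ref{s:app} contains the standard passage from formality to Koszulity.

\subsection*{Conventions}

We work over $\C$. Hermitian forms are positive definite, $T^*$ is the adjoint of an operator $T$, and $\{T,T'\}=TT'+T'T$. A non-negatively graded algebra $B$ is Koszul if $B_0$ is semi-simple and has a linear projective resolution, that is, one whose $i$-th term is generated in degree $i$ \cite{BGS}.

\section{Finite-dimensional modules}\label{s:fd}

\subsection{The Koszul resolution}\label{ss:res}

Let $v_i$ be a basis of $V$, with dual basis $v^i$. For $H$-modules $M$ and $N$ set
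\[
C(M,N)=\big(\Lambda V^*\otimes\Hom_\C(M,N)\big)^G .
\]
These are the morphism spaces of a graded category. Write $a(v)$ for the action of $v\in V$ on a module, put $\mathbf a=\sum_iv^i\otimes a(v_i)$, and let $d=[\mathbf a,-]$ be the graded commutator.

\begin{lem}\label{l:res}
We have $d^2=0$. The resulting dg category is quasi-equivalent to the dg category of projective resolutions of $H$-modules. In particular, $C(M,N)$ computes $\Ext_H(M,N)$.
\end{lem}

\begin{proof}
The relations \eqref{e:H} say that $\mathbf a^2=t\,\omega\otimes1+\sum_s\gamma_s\,\omega_s\otimes s$. The form $\omega_s$ spans the second exterior power of the plane $(1-s)V^*$, so $\omega_s\wedge s\theta=\omega_s\wedge\theta$ for all $\theta\in\Lambda V^*$. It follows that $\omega_s\otimes s$ commutes with every $G$-invariant element. Hence $d^2=[\mathbf a^2,-]=0$.

Let $\Lambda V^*$ act on $\Lambda V$ by contraction, with $v^i$ acting by $\iota^i$. Put $F_M=H\otimes_{\C G}(\Lambda V\otimes M)$, with differential
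\[
u\otimes\theta\otimes m\longmapsto\sum_i\big(u\otimes\iota^i\theta\otimes v_im-uv_i\otimes\iota^i\theta\otimes m\big).
\]
Its square is zero because $s$ acts trivially on the image of contraction with $\omega_s$. By the PBW theorem \cite[Theorem 1.3]{EG}, $F_M$ has a filtration whose associated graded is the Koszul complex $SV\otimes\Lambda V\otimes M$. So $F_M$ is a projective resolution of $M$. Contraction defines a dg functor $C(M,N)\to\Hom_H(F_M,F_N)$. Its composite with the quasi-isomorphism $\Hom_H(F_M,F_N)\to\Hom_H(F_M,N)$ is bijective.
\end{proof}

Suppose that $V$ has a $G$-invariant $\Z$-grading for which $\omega$ has degree zero. Then $H$ is graded. The same proof shows that Lemma~\ref{l:res} holds for graded modules and morphisms of degree zero, if $C(M,N)$ is replaced by its part of internal degree zero.

\subsection{A criterion for formality}

We use the argument of \cite{DGMS} in the following form.

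\begin{lem}\label{l:formal}
Let $\mathcal E$ be a graded category with anticommuting square-zero derivations $d_1,d_2$ of degree one. Suppose that each morphism space is a direct sum $C=C'\oplus C''$ of graded subspaces stable under $d_1$ and $d_2$, such that:
\begin{enumerate}
\item[(i)] $d_1=d_2=0$ on $C'$;
\item[(ii)] there are operators $g_1,g_2$ on $C''$ with $\{d_a,g_b\}=\delta_{ab}$.
\end{enumerate}
Then the dg category $(\mathcal E,d_1)$ is formal.
\end{lem}

\begin{proof}
The kernel of $d_2$ is a dg subcategory, and the image of $d_2$ is a dg ideal in it. By (ii), $C''$ is acyclic for both differentials, so $\ker d_2=C'\oplus d_2C''$. The space $d_2C''$ is stable under $g_1$, and is therefore acyclic for $d_1$. Thus the dg functors
$\mathcal E\leftarrow\ker d_2\to\ker d_2/\im d_2$
are quasi-equivalences. The last category has zero differential.
\end{proof}

\subsection{Harmonic forms}

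Since $G$ lies in a maximal compact subgroup of $Sp(V)$, it commutes with an antilinear map $j\colon V\to V$ such that $j^2=-1$ and $\omega(u,jv)$ is a Hermitian form. We take the basis $v_i$ to be orthonormal. Note that $\omega(ju,jv)=\overline{\omega(u,v)}$, and similarly for $\omega_s$.

Let $M$ be a finite-dimensional $H_\kappa$-module with a $G$-invariant Hermitian form. Put $b(v)=a(jv)^*$. This is linear in $v$ and $G$-equivariant, and
\[
[b(u),b(v)]=-\kappa(ju,jv)^*=-\bar t\,\omega(u,v)-\sum_s\bar\gamma_s\,\omega_s(u,v)\,s^{-1}.
\]
So $b$ makes $M$ a module over another symplectic reflection algebra. Let $\mathbf b=\sum_iv^i\otimes b(v_i)$. By Lemma~\ref{l:res}, if $M$ and $N$ both have such forms, then $d_1=[\mathbf a,-]$ and $d_2=[\mathbf b,-]$ have square zero on the Hilbert space $C(M,N)$.

Let $\Omega$ denote multiplication by $\omega$. It commutes with $d_1$ and $d_2$. We claim that
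\begin{equation}\label{e:kahler}
[\Omega^*,d_2]=d_1^*,\qquad[\Omega^*,d_1]=-d_2^* .
\end{equation}
Indeed, let $\iota_v$ be contraction with $v$, so that $[\Omega,\iota_v]$ is multiplication by $-\omega(v,-)$. Since $a(v)^*=-b(jv)$, we have $d_1^*=-\sum_i\iota_{v_i}\otimes[b(jv_i),-]$. The basis dual to $jv_i$ is $\omega(v_i,-)$, so $[\Omega,d_1^*]=d_2$. In the same way, $b(v)^*=a(jv)$ gives $[\Omega,d_2^*]=-d_1$. Taking adjoints gives \eqref{e:kahler}.

\begin{prop}\label{p:KN}
If $M$ is semi-simple, the form can be chosen so that $\mathbf a\mathbf b+\mathbf b\mathbf a=0$.
\end{prop}

\begin{proof}
The reductive group $\Aut_G(M)$ acts on $\Hom_G(V,\End M)$. A limit of $a$ under a one-parameter subgroup is the associated graded of a filtration by submodules, so it lies in the orbit of $a$. By the Hilbert--Mumford criterion this orbit is closed. We may therefore choose the form so that $\sum_i\|a(v_i)\|^2$ is minimal on the orbit. Differentiating, we find that $\mu=\sum_i[a(v_i)^*,a(v_i)]$ satisfies $\tr(X\mu)=0$ for every Hermitian $X\in\End_G(M)$. Since $\mu$ is itself such an element, $d_1^*\mathbf a=\mu=0$.

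Let $\Theta=\mathbf a\mathbf b+\mathbf b\mathbf a=d_1\mathbf b=d_2\mathbf a$. Then $d_2\Theta=0$. As $\Omega^*\mathbf a=0$, equation \eqref{e:kahler} gives $\Omega^*\Theta=d_1^*\mathbf a=0$. Hence $d_1^*\Theta=[\Omega^*,d_2]\Theta=0$, and $\|\Theta\|^2=\langle\mathbf b,d_1^*\Theta\rangle=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:fd} and Corollary~\ref{c:CM}}

Give each finite-dimensional semi-simple module a form as in Proposition~\ref{p:KN}. Then $\{d_1,d_2\}=0$ on $C=C(M,N)$. Substituting \eqref{e:kahler} gives
\[
\{d_1,d_2^*\}=\{d_2,d_1^*\}=0,\qquad\Box:=\{d_1,d_1^*\}=\{d_2,d_2^*\}.
\]
The self-adjoint operator $\Box$ commutes with $d_a$ and $d_a^*$. So Lemma~\ref{l:formal} applies with $C'=\ker\Box$, $C''=\im\Box$ and $g_a=d_a^*\Box^{-1}$. Moreover, $[\Omega,\Box]=\{d_1,d_2\}=0$. Since $\Omega^k\colon C^{n-k}\to C^{n+k}$ is bijective, it is bijective on the kernels of $\Box$. This proves Theorem~\ref{t:fd}.

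Now let $t=0$, and let $\cC$ be the category of finite-dimensional modules killed by a power of $\m$. It is the extension closure of the finitely many simple $H/\m H$-modules. Let $I$ be the injective hull of $N\in\cC$, and let $N\subset N'\subset I$ with $N'$ finitely generated. By the Artin--Rees lemma, the submodule $\m^kN'$ meets $N$ trivially for large $k$, so it is zero. Thus $I$ is a union of objects of $\cC$. For $M\in\cC$ the functor $\Ext^i_H(M,-)$ commutes with filtered unions. Hence every class in $\Ext^i_H(M,N)$, with $i>0$, is killed by some inclusion $N\subset N'$ in $\cC$.

By Proposition~\ref{p:app}, $\cC$ is equivalent to the category of finite-dimensional nilpotent modules over a Koszul algebra $B$. A pseudocompact algebra is determined, up to Morita equivalence, by its modules of finite length \cite[Chapter IV]{Gab}. This proves Corollary~\ref{c:CM}.

\section{Category $\cO$}\label{s:O}

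We begin this section by rewriting \eqref{e:harm} in terms of the Koszul complex of a module. We then prove Theorem~\ref{t:harm}, deduce a Hodge decomposition of $C(M,N)$, and finally prove Theorem~\ref{t:O}.

\subsection{The Koszul complex of a module}

We normalize the parameters so that the relations are $[x_i,x_l]=[y_i,y_l]=0$ and
\begin{equation}\label{e:rca}
[y_l,x_i]=\kappa_{li}:=t\,\delta_{li}-\sum_sc_s\,\langle(1-s)x_i,y_l\rangle\,s .
\end{equation}
They are determined by $t$ and the central element $\sfc=\sum_sc_ss$ of $\C W$. The Euler element $\eu=\sum_ix_iy_i-\sfc$ satisfies $[\eu,x_i]=tx_i$ and $[\eu,y_i]=-ty_i$. The algebra $H$ has $t=1$, and is graded by $\deg x_i=1$, $\deg y_i=-1$.

Fix $\lambda\in\C$. Let $\cO_\lambda\subset\cO$ consist of the modules on which the eigenvalues of $\eu$ lie in $\lambda+\Z$. Category $\cO$ is a finite direct sum of such subcategories, so it is enough to treat $\cO_\lambda$. For $M\in\cO_\lambda$, let $M_r$ be the generalized eigenspace of $\eu$ for $\lambda+r$. It is finite-dimensional, and zero for $r\ll0$. This grading makes $\cO_\lambda$ a full subcategory of the category of graded $H$-modules, closed under extensions. If $M$ is simple, then $\eu=\lambda+r$ on $M_r$.

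Let $K(M)=\Lambda\h^*\otimes M$, with the diagonal action of $W$, and put
\[
K^k_m(M)=\Lambda^k\h^*\otimes M_{m-k},\qquad K_m(M)=\bigoplus_kK^k_m(M).
\]
We call $m$ the \emph{height}. On $\Lambda\h^*$, let $\xi_i$ be multiplication by $x_i$, so that $\xi_i^*$ is contraction with $y_i$. The operators
\[
Q=\sum_i\xi_i^*\otimes x_i,\qquad S=\sum_i\xi_i\otimes y_i
\]
have square zero, commute with $W$, and preserve the height. Let $\epsilon$ be the operator given on $K_m(M)$ by $\lambda+mt+\sfc$. On $\Lambda\h^*\otimes M_r$ we have
\begin{align}
\{Q,S\}&=1\otimes\sum_ix_iy_i+\sum_{i,l}\xi_l\xi_i^*\otimes[y_l,x_i],\label{e:QS}\\
\epsilon&=1\otimes(\lambda+rt+\sfc)+\sum_{i,l}\xi_l\xi_i^*\otimes\kappa_{li}.\label{e:eps}
\end{align}
The first formula uses only $\{\xi_i^*,\xi_l\}=\delta_{il}$. For the second, observe that $\sum_{i,l}\langle(1-s)x_i,y_l\rangle\,\xi_l\xi_i^*$ is the derivation of $\Lambda\h^*$ that extends $1-s$. Since $1-s$ has rank one on $\h^*$, this derivation equals $1-s$ on all of $\Lambda\h^*$. In particular, $\{Q,S\}=\epsilon$ when $M$ is simple.

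Now let $L\in\cO_\lambda$ be simple, and suppose that each $L_r$ has a $W$-invariant Hermitian form. For $z=(z_1,z_2)\in\C^2$ put
\begin{gather*}
x_i(z)=z_1x_i-z_2y_i^*,\qquad y_i(z)=z_1y_i+z_2x_i^*,\\
t_z=z_1^2-z_2^2,\qquad\sfc_z=z_1^2\,\sfc-z_2^2\sum_s\bar c_ss^{-1},\qquad\lambda_z=z_1^2\lambda-z_2^2\bar\lambda .
\end{gather*}
Define $\kappa_{li}(z)$, $Q_z$, $S_z$ and $\epsilon_z$ from these data by the formulas above. Then \eqref{e:QS} and \eqref{e:eps} hold for each $z$, and
\begin{equation}\label{e:Qz}
Q_z=z_1Q-z_2S^*,\qquad S_z=z_1S+z_2Q^*,\qquad\epsilon_z=z_1^2\epsilon-z_2^2\epsilon^* .
\end{equation}
We call the forms \emph{harmonic} if the following hold for all $m\in\Z$ and all $z$:
\begin{enumerate}
\item[$(\mathrm A_m)$] $[x_i(z),x_l(z)]=0$ on $L_{m-2}$;
\item[$(\mathrm B_m)$] $[y_l(z),x_i(z)]=\kappa_{li}(z)$ on $L_{m-1}$;
\item[$(\mathrm C_m)$] $\sum_ix_i(z)y_i(z)=\lambda_z+mt_z+\sfc_z$ on $L_m$.
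\end{enumerate}
These three conditions involve only the forms on the $L_r$ with $r\le m$. Their coefficients of $z_1z_2$ are the equations \eqref{e:harm}. Since $x_i(z)^*=y_i(-\bar z_2,\bar z_1)$, the operators $y_i(z)$ also commute if the forms are harmonic. In that case, for each $z$, the space $L$ is a module over the algebra with parameters $(t_z,\sfc_z)$, and
\begin{equation}\label{e:dirac}
\{Q_z,S_z\}=\epsilon_z .
\end{equation}

\subsection{Extending a complex}

The inductive step is the following piece of linear algebra.

\begin{lem}\label{l:extend}
Let $\epsilon\in\C$. Let $K^1,K^2,\dots$ be finite-dimensional Hilbert spaces, with maps $Q\colon K^{k+1}\to K^k$ and $S\colon K^k\to K^{k+1}$, such that:
\begin{enumerate}
\item[(a)] $Q^2=(S^*)^2=\{Q,S^*\}=0$ on $K^k$ for $k\ge3$;
\item[(b)] $\{Q,S\}=\epsilon$ and $\{Q,Q^*\}=\{S,S^*\}$ on $K^k$ for $k\ge2$.
\end{enumerate}
Then there are a Hilbert space $K^0$, a surjection $Q\colon K^1\to K^0$ and an injection $S\colon K^0\to K^1$, such that \textup{(a)} holds for $k\ge2$ and \textup{(b)} holds for $k\ge0$.
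\end{lem}

\begin{proof}
Write $\epsilon=\zeta|\epsilon|$ with $|\zeta|=1$. Put $e=2|\epsilon|$ and
\[
P_1=(Q+\zeta S^*)/\sqrt2,\qquad P_2=(Q-\zeta S^*)/\sqrt2 .
\]
Condition (a) says that $\{P_a,P_b\}=0$ for $a,b\in\{1,2\}$. Separating Hermitian and skew-Hermitian parts shows that (b) is equivalent to
\begin{equation}\label{e:P}
\{P_1,P_2^*\}=0,\qquad\{P_1,P_1^*\}=\{P_2,P_2^*\}+e .
\end{equation}

Let $U\subset K^2$ and $U'\subset K^1$ be the common kernels of $P_1^*$ and $P_2^*$. On $U$, equation \eqref{e:P} and its adjoint give
\[
P_2^*P_1=P_1^*P_2=0,\qquad P_1^*P_1=P_2^*P_2+e .
\]
It follows from this and (a) that $P_2^*P_2$ preserves $U$. Since $K^2=U+P_1K^3+P_2K^3$, we have
\begin{equation}\label{e:K1}
K^1=P_1U\oplus P_2U\oplus P_1P_2K^3\oplus U' .
\end{equation}
The sum is orthogonal, because $P_1U\perp P_2K^2$ and $P_2U\perp P_1K^2$, while $P_1P_2K^3$ lies in both $P_1K^2$ and $P_2K^2$.

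Choose an orthonormal basis of $U$ consisting of eigenvectors $u$ of $P_2^*P_2$, with eigenvalues $\rho=\rho(u)\ge0$. The vectors $P_1u$ and $P_2u$ are then all mutually orthogonal, with $\|P_1u\|^2=\rho+e$ and $\|P_2u\|^2=\rho$. Choose also an orthonormal basis of $U'$. We define $K^0$ to have the following orthogonal basis:
\begin{itemize}
\item a vector $\hat u$ with $\|\hat u\|^2=\rho(\rho+e)$, for each basis vector $u\in U$ with $\rho>0$;
\item if $e>0$, a vector $\hat u'$ with $\|\hat u'\|^2=e$, for each basis vector $u'\in U'$.
\end{itemize}
In the remaining cases we put $\hat u=0$ and $\hat u'=0$. Define $P_1,P_2\colon K^1\to K^0$ to be zero on $P_1P_2K^3$, and by
\[
P_2(P_1u)=\hat u,\quad P_1(P_2u)=-\hat u,\quad P_1(P_1u)=P_2(P_2u)=0,\quad P_1u'=\hat u',\quad P_2u'=0 .
\]
Then $\{P_a,P_b\}=0$ on $U$ and on $P_1K^3+P_2K^3$, hence on $K^2$. Both $P_1+P_2$ and $P_1-P_2$ map $K^1$ onto $K^0$, so $Q$ is surjective and $S$ is injective.

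It remains to check \eqref{e:P} on $K^1$ and $K^0$. The new adjoints are given by
\[
P_2^*\hat u=\rho\,P_1u,\qquad P_1^*\hat u=-(\rho+e)P_2u,\qquad P_1^*\hat u'=e\,u',\qquad P_2^*\hat u'=0 .
\]
From these we see that the three operators $\{P_1,P_2^*\}$, $\{P_1,P_1^*\}$, $\{P_2,P_2^*\}$ act by $0$, $\rho+e$, $\rho$ on each of $P_1u$, $P_2u$, $\hat u$. They act by $0$, $e$, $0$ on $u'$ and $\hat u'$.

Finally, let $w=P_1P_2v$ with $v\in K^3$, so that $P_1w=P_2w=0$. Write $D_a=\{P_a,P_a^*\}$ on $K^2$ and $K^3$. By (a), $D_aP_av=P_aD_av$. Using (a), and \eqref{e:P} on $K^2$ and $K^3$, we obtain
\begin{align*}
P_1P_2^*w&=-P_1P_1P_2^*P_2v=0,\\
P_1P_1^*w&=P_1D_1P_2v=P_1P_2(D_2+e)v,\\
P_2P_2^*w&=-P_2D_2P_1v=-P_2P_1(D_1-e)v=P_1P_2D_2v .
\end{align*}
So \eqref{e:P} holds on $w$. By \eqref{e:K1}, this completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:harm}}

We construct harmonic forms on the spaces $L_m$ by induction on $m$. In the lowest degree of $L$ we take any $W$-invariant form. There $\lambda+m+\sfc$ acts by zero, so the three conditions hold.

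Let $m$ be above the lowest degree, and assume that $(\mathrm A_r)$, $(\mathrm B_r)$ and $(\mathrm C_r)$ hold for all $r<m$. The spaces $K^k_m=K^k_m(L)$ with $k\ge1$ already have forms. For $k\ge3$, condition $(\mathrm A_{m-k+2})$ gives $Q_z^2=0$ on $K^k_m$. For $k\ge2$, conditions $(\mathrm B_{m-k+1})$ and $(\mathrm C_{m-k})$, together with \eqref{e:QS} and \eqref{e:eps}, give $\{Q_z,S_z\}=\epsilon_z$ on $K^k_m$. By \eqref{e:Qz}, these are exactly the hypotheses (a) and (b) of Lemma~\ref{l:extend} for the multiplicity spaces $\Hom_W(\sigma,K^k_m)$, on which $\epsilon$ is a scalar. Applying the lemma for each $\sigma$, we obtain a unitary $W$-module $K^0$, with a surjection $Q\colon K^1_m\to K^0$ and an injection $S\colon K^0\to K^1_m$. Their composite is the endomorphism $\epsilon-QS$ of $K^1_m$.

Since $L$ is simple, it is generated by its lowest degree over $\C[\h]$, and no nonzero vector of higher degree is killed by $\h$. So $Q\colon K^1_m\to L_m$ is surjective and $S\colon L_m\to K^1_m$ is injective. Their composite is also $\epsilon-QS$. Hence $K^0$ and $L_m$ are both identified with the image of $\epsilon-QS$, compatibly with $Q$ and $S$. We use this identification to define the form on $L_m$.

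We now have $Q_z^2=0$ on $K^2_m$, which is $(\mathrm A_m)$. We also have $\{Q_z,S_z\}=\epsilon_z$ on $K^0_m$, which is $(\mathrm C_m)$, and on $K^1_m=\h^*\otimes L_{m-1}$. On $\h^*$ the operators $\xi_l\xi_i^*$ are the matrix units. So the last identity, together with $(\mathrm C_{m-1})$, \eqref{e:QS} and \eqref{e:eps}, gives $(\mathrm B_m)$. This completes the induction.

\subsection{The height filtration}\label{ss:height}

From now on, for $M,N\in\cO_\lambda$, we write $C=C(M,N)$ for the part of internal degree zero of the complex of Section~\ref{ss:res}. It computes $\Ext(M,N)$ in the category of graded modules.

We have $\Lambda V^*=\Lambda\h^*\otimes\Lambda\h$. Let $\xi_i$ and $\eta_i$ be left multiplication by the linear forms dual to $y_i$ and $x_i$, so that $\Omega=\sum_i\xi_i\eta_i$. Identifying $\Lambda\h$ with the dual of $\Lambda\h^*$, we get
\[
C=\prod_mC_m,\qquad C_m=\Hom_W\big(K_m(M),K_m(N)\big).
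\]
Each $C_m$ is finite-dimensional, and $C_m=0$ for $m\ll0$. A map $K^k_m(M)\to K^{k'}_m(N)$ has cohomological degree $k+k'$.

For $f\in\Hom_\C(M,N)$, write $x^Nf=x\circ f$ and $x^Mf=f\circ x$. Then $d=d^0+d^+$, where
\begin{equation}\label{e:d}
d^0=\sum_i\big(\xi_i\,y_i^N-\eta_i\,x_i^M\big),\qquad d^+=\sum_i\big(\eta_i\,x_i^N-\xi_i\,y_i^M\big).
\end{equation}
The operator $d^0$ preserves the height $m$, and $d^+$ raises it by one. We will also need
\begin{equation}\label{e:h}
h=\sum_i\big(\xi_i^*\,x_i^N+\eta_i^*\,y_i^M\big),
\end{equation}
which preserves the height and has cohomological degree $-1$.

The operators $\sum_i\xi_iy_i^N$ and $\sum_i\xi_i^*x_i^N$ are composition with $S$ and $Q$ on $K(N)$. Up to the common sign $(-1)^{k'}$, the operators $\sum_i\eta_ix_i^M$ and $\sum_i\eta_i^*y_i^M$ are composition with $Q$ and $S$ on $K(M)$. Each of the first two operators anticommutes with each of the last two. In particular,
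\begin{equation}\label{e:kunneth}
H^\bullet(C_m,d^0)=\Hom_W\big(H_\bullet(K_m(M),Q),\,H^\bullet(K_m(N),S)\big).
\end{equation}

Write $C_{>m}=\prod_{r>m}C_r$. If $H^i(C_r,d^0)=0$ for all $r>m$, then $H^i(C_{>m},d)=0$, since a primitive of a cocycle can be constructed one height at a time.

Let $m_\sigma$ be the lowest degree of $L(\sigma)$. The module $\Delta(\sigma)$ is free over $\C[\h]$ and $\nabla(\sigma)$ is cofree over $\C[\h^*]$. So the $Q$-homology of $K(\Delta(\sigma))$ and the $S$-cohomology of $K(\nabla(\sigma))$ are both equal to $K^0_{m_\sigma}=\sigma$. It follows that the projections
\begin{equation}\label{e:lowest}
C(\Delta(\sigma),N)\to\Hom_W(\sigma,K_{m_\sigma}(N)),\qquad C(M,\nabla(\sigma))\to\Hom_W(K_{m_\sigma}(M),\sigma)
\end{equation}
to the lowest height $m_\sigma$ are quasi-isomorphisms. We deduce the following, which is essentially in \cite{Et1}.

\begin{lem}\label{l:full}
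If $I$ is injective in $\cO_\lambda$, then $H^i(C(M,I))=0$ for all $M\in\cO_\lambda$ and $i>0$. Hence $C(M,N)$ computes $\Ext_\cO(M,N)$.
\end{lem}

\begin{proof}
By \eqref{e:lowest}, $C(\Delta(\sigma),\nabla(\tau))$ has no cohomology in positive degrees. Projectives have standard filtrations and injectives have costandard filtrations, so the claim holds when $M$ is projective. It holds for $i=1$ and all $M$, because $\cO_\lambda$ is closed under extensions. The general case follows by dimension shifting in $M$.
\end{proof}

\subsection{The Hodge decomposition}

Let $M$ and $N$ be simple objects of $\cO_\lambda$, with harmonic forms. Substituting $x_i(z)$ and $y_i(z)$ into \eqref{e:d} and \eqref{e:h} gives operators $d_z$, $d^0_z$, $d^+_z$ and $h_z$ on $C$. They are linear in $z$, and we write $d_z=z_1d_1+z_2d_2$, and so on. Thus $d_1=d$. By Lemma~\ref{l:res}, $d_z^2=0$ for all $z$, so $d_1$ and $d_2$ are anticommuting square-zero derivations.

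\begin{lem}\label{l:ident}
For all $z$ we have $h_z^2=0$ and $\{d^0_z,h_z\}=\{d^+_z,h_z\}=0$. Moreover,
\begin{equation}\label{e:conj}
d_z-h_z=\exp(\Omega)\,(d^0_z-h_z)\exp(-\Omega).
\end{equation}
On each Hilbert space $C_m$ we have $(d_1^0)^*=-h_2$ and $(d_2^0)^*=h_1$.
\end{lem}

\begin{proof}
The identity $h_z^2=0$ holds because $Q_z^2=S_z^2=0$. By \eqref{e:dirac}, for $f\in C_m$ we have
\[
\{d^0_z,h_z\}f=\epsilon_z\circ f-f\circ\epsilon_z .
\]
This is zero, because $f$ is $W$-equivariant and $\epsilon_z$ is given by the same element of $\C W$ on $K_m(M)$ and on $K_m(N)$.

From $[\Omega,\xi_i^*]=-\eta_i$ and $[\Omega,\eta_i^*]=\xi_i$ we get $[\Omega,h_z]=-d_z^+$. Hence $\{d_z^+,h_z\}=-[\Omega,h_z^2]=0$. Since $\Omega$ is nilpotent and commutes with $d^0_z$ and $d^+_z$, we also get \eqref{e:conj}. The last assertion is read off from \eqref{e:d} and \eqref{e:h}, using $x_i(0,1)=-y_i^*$ and $y_i(0,1)=x_i^*$.
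\end{proof}

Expanding $\{d_z,h_z\}=0$ and $h_z^2=0$ in $z$, we obtain
\begin{equation}\label{e:box}
\{d_1,h_1\}=\{d_2,h_2\}=\{h_a,h_b\}=0,\qquad\Box:=\{d_2,h_1\}=-\{d_1,h_2\}.
\end{equation}
The operator $\Box$ has cohomological degree zero and commutes with $d_a$ and $h_a$. It is the sum of an operator that raises the height and the operator
\[
\Box_0=\{d_1^0,(d_1^0)^*\}=\{d_2^0,(d_2^0)^*\},
\]
which is self-adjoint on each $C_m$.

\begin{prop}\label{p:hodge}
There is a decomposition $C=C'\oplus C''$ that satisfies the conditions of Lemma~\ref{l:formal}. The space $C'$ has the same graded dimension as $\bigoplus_mH^\bullet(C_m,d^0)$. If $C_r=0$ for all $r<m$, then the projection $C\to C_m$ is surjective on cohomology.
\end{prop}

\begin{proof}
The kernel of $\Box_0$ on $C_m$ is isomorphic to $H^\bullet(C_m,d^0)$. For large $m$, the operator $\{Q,S\}=\epsilon$ is invertible on $K_m(N)$, so this cohomology vanishes by \eqref{e:kunneth}. Thus $\ker\Box_0$ is finite-dimensional. Solving one height at a time, we see that $\Box$ is bijective on $C_{>m}$ for large $m$.

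Since $C/C_{>m}$ is finite-dimensional, $\Box$ has a Fitting decomposition $C=C'\oplus C''$. Here $\Box$ is nilpotent on $C'$ and bijective on $C''$. For large $m$, the space $C'$ maps isomorphically onto the generalized kernel of $\Box$ on $C/C_{>m}$. On this quotient $\Box$ is block triangular, with semi-simple diagonal part $\Box_0$. So $C'$ and $\ker\Box_0$ have the same graded dimension. Both $C'$ and $C''$ are stable under $d_a$ and $h_a$. By \eqref{e:box}, condition (ii) of Lemma~\ref{l:formal} holds with $g_1=-h_2\Box^{-1}$ and $g_2=h_1\Box^{-1}$.

To prove condition (i), we compute the cohomology of the square-zero operator $d_a-h_a$ in two ways. By \eqref{e:conj}, it is isomorphic to the cohomology of $d_a^0-h_a$. The latter operator vanishes on $\ker\Box_0$ and preserves the complement $\im\Box_0$. Therefore
\[
\dim H(C,d_a-h_a)\ge\dim\ker\Box_0=\dim C' .
\]
On the other hand, $\{d_1-h_1,h_2\}=-\Box$ and $\{d_2-h_2,h_1\}=\Box$, so $C''$ is acyclic for $d_a-h_a$. Hence $H(C,d_a-h_a)=H(C',d_a-h_a)$. The inequality now forces $d_a-h_a=0$ on $C'$. As $d_a$ and $h_a$ have different degrees, $d_a=0$ on $C'$.

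For the last statement, note that $\Box$ induces $\Box_0$ on the quotient complex $C_m$. So $C'$ maps onto the kernel of $\Box_0$ on $C_m$, which represents all of its cohomology. The elements of $C'$ are cocycles.
\end{proof}

\subsection{Proof of Theorem~\ref{t:O}}

By Proposition~\ref{p:hodge} and Lemma~\ref{l:formal}, the dg category formed by the simple objects of $\cO_\lambda$ is formal. By Lemma~\ref{l:full}, every $\Ext$ class of positive degree is killed by an embedding into an injective object of $\cO_\lambda$. So Proposition~\ref{p:app}, applied to graded $H$-modules, shows that $\cO_\lambda$ is equivalent to the category of finite-dimensional nilpotent modules over a Koszul algebra $B$. The objects of $\cO_\lambda$ have bounded Loewy length, so $B$ is finite-dimensional.

We give the simple $B$-modules degree zero. Koszulity means that each $\Ext^i$ between simple modules is concentrated in a single internal degree, the one that corresponds to a linear resolution. The module $\Delta(\sigma)$ is the quotient of an indecomposable projective by the trace of other projectives. So it is graded, and the map $\Delta(\sigma)\to L(\sigma)$ is homogeneous. Let $N$ be simple, and consider
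\[
C(L(\sigma),N)\to C(\Delta(\sigma),N)\to\Hom_W(\sigma,K_{m_\sigma}(N)).
\]
The second map is a quasi-isomorphism by \eqref{e:lowest}. The composite is the projection to the lowest height, so it is surjective on cohomology by Proposition~\ref{p:hodge}. Hence
$\Ext^i_\cO(L(\sigma),N)\to\Ext^i_\cO(\Delta(\sigma),N)$
is surjective for all $i$. It follows that the minimal graded projective resolution of $\Delta(\sigma)$ is linear.

In the same way, the second map of \eqref{e:lowest} shows that $\Ext^i_\cO(M,L(\sigma))\to\Ext^i_\cO(M,\nabla(\sigma))$ is surjective for simple $M$. So $\nabla(\sigma)$ has a linear injective resolution. This completes the proof of Theorem~\ref{t:O}.

\subsection{Proof of Corollaries~\ref{c:KL} and~\ref{c:Hecke}}

On $K(L(\tau))$ we have $\{Q,Q^*\}=\{S,S^*\}$. So the $Q$-homology and the $S$-cohomology are represented by the same space of harmonic elements. The operator $\epsilon=\{Q,S\}$ vanishes on this space. Hence $\sigma$ can occur in it only if $L(\sigma)\in\cO_\lambda$, and then only in height $m_\sigma$. By \eqref{e:lowest}, its multiplicity in degree $i$ equals both $\dim\Ext^i_\cO(\Delta(\sigma),L(\tau))$ and $\dim\Ext^i_\cO(L(\tau),\nabla(\sigma))$. The first displayed formula of Corollary~\ref{c:KL} now follows from \eqref{e:kunneth} and Proposition~\ref{p:hodge}.

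The classes of standard and costandard modules are dual for the graded Euler form. So Theorem~\ref{t:O} gives $[L(\tau)]=\sum_\sigma p_{\sigma\tau}(-v)[\Delta(\sigma)]$ in the graded Grothendieck group. Since $B$ is generated in degrees zero and one, the grading of $\Delta(\sigma)$ splits its radical filtration. This gives the second formula.

By \cite[Theorem 5.15]{GGOR}, the Hecke algebra is the opposite of the endomorphism algebra of a projective object of $\cO$, for suitable parameters. The hypothesis made there, that the Hecke algebra has dimension $|W|$, is now known \cite{Et2}. Grading this projective so that it is generated in degree zero proves Corollary~\ref{c:Hecke}.

\appendix
\section{From formality to Koszulity}\label{s:app}

In this appendix we prove a well-known statement in the form that we need. Let $\mathcal A$ be the category of modules, or of graded modules, over an algebra. Let $L_1,\dots,L_r$ be pairwise non-isomorphic simple objects with $\End(L_i)=\C$, and let $\cC$ be their extension closure. Put $L=\bigoplus_iL_i$ and $E=\Ext^\bullet_{\mathcal A}(L,L)$, and assume that $E$ is finite-dimensional.

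Consider the quiver whose arrows $i\to l$ form a basis of the dual of $\Ext^1(L_i,L_l)$. Let $B$ be the quotient of its path algebra by the quadratic relations given by the image of the dual of the multiplication $E^1\otimes_{E^0}E^1\to E^2$.

\begin{prop}\label{p:app}
Suppose that the dg category formed by projective resolutions of the $L_i$ is formal.
\begin{enumerate}
\item[(a)] The category $\cC$ is equivalent to the category of finite-dimensional nilpotent $B$-modules.
\item[(b)] Suppose also that, for $N\in\cC$ and $i>0$, every class in $\Ext^i_{\mathcal A}(L,N)$ is killed by some monomorphism $N\to N'$ in $\cC$. Then $E$ and $B$ are Koszul.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite{BK}, the triangulated subcategory of $D(\mathcal A)$ generated by the $L_i$ is the homotopy category of twisted complexes over this dg category, and it depends only on the quasi-equivalence class. So we may replace the dg category by $E$, with zero differential. The objects of $\cC$ correspond to twisted complexes without shifts. Such a complex consists of finite-dimensional spaces $U_i$ and a strictly triangular element
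\[
\theta\in\bigoplus_{i,l}\Hom(U_i,U_l)\otimes\Ext^1(L_i,L_l),\qquad\theta^2=0 .
\]
This is the same as a nilpotent $B$-module $U=\bigoplus_iU_i$. As $E^{<0}=0$ and $E^0=\C^r$, the morphisms are the homomorphisms of $B$-modules. This proves (a). It also shows that $\Ext^\bullet_{\mathcal A}(L,U)$ is the cohomology of $U\otimes_{E^0}E$, with the right $E$-linear differential $\theta$.

For (b), let $U^{(k)}$ be the dual of the right module $B/B_{>k}$. It is an injective $B/B_{>k}$-module. Given a monomorphism $U^{(k)}\to N'$ in $\cC$, the inclusion $U^{(k)}\subset U^{(l)}$ therefore factors through $N'$ for large $l$. So the hypothesis implies that $\varinjlim_k\Ext^i_{\mathcal A}(L,U^{(k)})=0$ for $i>0$. For $i=0$, the limit is the socle $B_0^\vee\cong E^0$, where $\vee$ denotes the linear dual. In other words,
\[
\cdots\to B_2^\vee\otimes_{E^0}E\to B_1^\vee\otimes_{E^0}E\to B_0^\vee\otimes_{E^0}E\to E^0\to0
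\]
is exact. This is a linear projective resolution, so $E$ is Koszul. Up to passing to the opposite algebra, $B$ is the quadratic dual of $E$. Hence $B$ is Koszul by \cite[Propositions 2.2.1 and 2.9.1]{BGS}.
\end{proof}

\end{document}
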